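\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\title{Planar Maps as Minors of Lagrangian Matroids\\ over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newenvironment{proof}{\paragraph{Proof}}{\hspace*{\fill}$\diamond$\vskip 5pt}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}
\maketitle

\section*{Introduction}

The purpose of this paper is to determine the position of planar maps among
representable Lagrangian matroids. Bouchet \cite{bou} attached a Lagrangian
matroid, or $\Delta$-matroid, to every map on a surface. Booth, Borovik and
Gelfand \cite{bbg} represented it by a Lagrangian subspace, much as the matroid
of a graph is represented by its cycle space. For graphs and matroids, the role
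of planarity is explained by the grid theorem: excluding a planar minor is the
same thing as bounding the branch-width. This is due to Robertson and Seymour
\cite{rs} for graphs, and to Geelen, Gerards and Whittle \cite{ggw} for matroids
over a finite field.

We prove the grid theorem for Lagrangian matroids over \emph{every} finite field,
in orthogonal, symplectic and unitary geometry alike. Thus a skew-symmetric,
symmetric or Hermitian matrix over a finite field either decomposes along cuts
of bounded rank, or can be reduced by principal pivots and deletions to the
matrix of any given planar map.

The theorem contains that of \cite{ggw}. Its special case for symmetric matrices
over $\F_2$ with zero diagonal is a conjecture of Oum \cite{oum09} on
pivot-minors, established in \cite{oum05,oum09} for bipartite graphs, line graphs
and circle graphs. Geelen, Kwon, McCarty and Wollan \cite{gkmw} proved the weaker
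statement for vertex-minors, and pointed out that their main lemma is false for
pivots. Over the other finite fields, the closest earlier results are \cite{ggw}
and the theory of matrices of bounded branch-width developed by Oum \cite{oum12}
and Kant\'e \cite{kante}. None of the earlier grid theorems is used below.

The proof has two halves. We first find, in a matrix of large branch-width, many
copies of one connected block of large rank. These repeated blocks are relatives
of the constellations of \cite{gkmw}. We raise the rank one unit at a time, as
Geelen and Joeris \cite{gj} do for necklaces in graphs, using the blocking
sequences of \cite{bcg}; a way of shortening such sequences by local
complementation appears in \cite{ko}. We then extract planar maps from the
repeated block. A planar map has many singular principal submatrices, and over a
general field these have to be manufactured. The tool, in both halves, is that an
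invertible linear recurrence over a finite field is periodic.

\section{Lagrangian matroids and planar maps}

\subsection{Lagrangian subspaces and their minors}

Fix a finite field $\F$ of characteristic $\ell$, an automorphism
$c\mapsto\bar c$ of order $1$ or $2$, and a sign $\eps=\pm1$. For a scalar, vector
or matrix $M$ put $M^\dagger=\eps\overline{M}^{\top}$. A \emph{matrix on} a finite
set $E$ is an $E\times E$ matrix $A$ with $A^\dagger=A$. This covers symmetric,
skew-symmetric and Hermitian matrices. We write $A[X,Y]$ for a submatrix and
$A[X]$ for $A[X,X]$.

The space $L_A=\{(t,At)\mid t\in\F^E\}$ is a Lagrangian subspace of
$\F^E\oplus\F^E$ for the form $\bar t^{\top}s'-\eps\bar s^{\top}t'$. The bases of
its Lagrangian matroid are the sets $X\cup(E\setminus X)^*$ with $A[X]$
nonsingular. Two subspaces are \emph{equivalent} if they differ by relabelling
$E$ and by the following operations at single elements $e$:
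$$
\hbox{\emph{scaling} }(t_e,s_e)\mapsto(ct_e,\bar c^{-1}s_e),\qquad
\hbox{\emph{swapping} }(t_e,s_e)\mapsto(-\eps s_e,t_e).
$$
Swapping interchanges $e$ and $e^*$ in the matroid. Every Lagrangian subspace is
equivalent to some $L_A$; see \cite{oum12,kante}. If $D=A[Y]$ is nonsingular and
$Q=E\setminus Y$, then swapping $L_A$ on $Y$ gives $L_{A*Y}$, where
$$
A*Y=\begin{pmatrix}-\eps D^{-1}&-D^{-1}A[Y,Q]\\ -\eps A[Q,Y]D^{-1}&A/Y\end{pmatrix},
\qquad A/Y=A[Q]-A[Q,Y]D^{-1}A[Y,Q].
$$
This is the \emph{pivot} of $A$ on $Y$.

The \emph{deletion} $L\backslash e$ consists of the vectors of $L$ with $t_e=0$,
and the \emph{contraction} $L/e$ of those with $s_e=0$, with the coordinates at
$e$ then forgotten. A \emph{minor} is obtained by deletions, contractions and
equivalence. Deletion in $L_A$ removes a row and a column of $A$, and contraction
of a set $Y$ as above gives $L_{A/Y}$. If column $e$ is zero, then $L_A/e=L_A\backslash e$.
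Otherwise $L_A/e$ is obtained, up to equivalence, by pivoting on a set of size at
most two containing $e$ and then deleting $e$. So minors are Lagrangian, and up to
equivalence they are the principal submatrices of pivots.

For a graph $G$ with oriented edges let $L(G)$ consist of the pairs $(t,s)$ with
$t$ in the cycle space and $s$ in the cut space. Minors of $G$ give minors of
$L(G)$. When $G$ is drawn on the sphere, $L(G)$ represents the Lagrangian matroid
of this map \cite{bou,bbg}.

\subsection{Branch-width}

Let $L_X$ be the space of vectors of $L$ supported on $X\subseteq E$, and put
$\lambda(X)=|X|-\dim L_X$. For $L=L_A$ we have
$\lambda(X)=\rk A[E\setminus X,X]$. This function is symmetric, submodular,
invariant under equivalence, and does not increase in minors. The
\emph{branch-width} of $L$, also called the rank-width of $A$, is the least $w$ for
which $E$ is the set of leaves of a cubic tree all of whose edges split off sets
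with $\lambda\le w$.

A set $W$ is \emph{well-linked} if
$\lambda(X)\ge\min(|X\cap W|,|W\setminus X|)$ for all $X$. By a theorem of Oum and
Seymour \cite{os}, if the branch-width exceeds $r$ then there is a well-linked set
of size $r$. Put $g(j)=j+16^j$.

\begin{thm}\label{main}
For every finite field\/ $\F$ and every planar graph $G$ there is an integer $r$
such that the following hold for every Lagrangian subspace $L$ over\/ $\F$ of
orthogonal, symplectic or unitary type.
\begin{itemize}
\item If the branch-width of $L$ exceeds $r$, then $L(G)$ is a minor of $L$.
\item If\/ $W$ is a well-linked set of size at least $r$, then $L(G)$ is a minor
of $L$, and it can be located so that every set $X$ with $\lambda(X)\le j$ and
$|X\cap W|\le j$ contains at most $g(j)$ of its elements.
\end{itemize}
\end{thm}

\subsection{Connectivity}

The next lemma collects Lagrangian forms of results of Bixby and Tutte; compare
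\cite{oum05,oum12}. Call $L$ \emph{connected} if $\lambda(X)>0$ for all
$X\ne\emptyset,E$.

\begin{lem}\label{conn}
\begin{itemize}
\item[\rm(a)] For $e\in E$ and $C,D\subseteq E-e$,
$$\lambda_{L\backslash e}(C)+\lambda_{L/e}(D)\ge\lambda(C\cap D)+\lambda(C\cup D\cup e)-1.$$
\item[\rm(b)] For disjoint $S,T\subseteq E$, a sequence of pivots makes the rank of
$A[S,T]$ equal to $\min\{\lambda(X)\mid S\subseteq X\subseteq E\setminus T\}$.
\item[\rm(c)] If $L$ is connected, then so is $L\backslash e$ or $L/e$.
\end{itemize}
\end{lem}

\begin{proof}
Let $U\subseteq L_{C\cup e}$ be defined by $t_e=0$, and $U'\subseteq L_{D\cup e}$ by
$s_e=0$. These spaces map onto $(L\backslash e)_C$ and $(L/e)_D$. Their
intersection is $L_{C\cap D}$ and their sum lies in $L_{C\cup D\cup e}$. Counting
dimensions gives (a).

By (a), for $e\notin S\cup T$ one of the two ways of removing $e$ preserves the
minimum in (b). Removing all such elements proves (b).

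If (c) fails, take nontrivial sets $C,D$ making the left side of (a) zero. After
complementing $D$ if necessary, $C\cap D\ne\emptyset$ and $C\cup D\ne E-e$. Then
the right side is positive.
\end{proof}

Call $L$, or a matrix for it, \emph{cohesive} if
$\min(|X|,|E\setminus X|)\le g(\lambda(X))$ for all $X$. The following argument is
adapted from \cite{ggrw}.

\begin{lem}\label{cohesive}
Suppose that $W$ is well-linked in $L$, but not in $L\backslash e$ or $L/e$ for any
$e\notin W$. Then $\lambda(X)\le j$ and $|X\cap W|\le j$ imply $|X|\le g(j)$. In
particular $L$ is cohesive.
\end{lem}

\begin{proof}
As $\lambda(X\setminus W)\le2j$, it suffices to show by induction on $j$ that a set
$X$ disjoint from $W$ with $\lambda(X)=j$ has at most $(4^j-1)/3$ elements.

Let $e\in X$, and let $L'$ be $L\backslash e$ or $L/e$, with connectivity function
$\lambda'$. We claim that $X-e$ is a union of two sets with $\lambda'<j$. This is
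clear if $\lambda'(X-e)<j$. Otherwise $L'_{E\setminus X}=L_{E\setminus X}$, so
$\lambda'(Y-e)=\lambda(Y)$ for all $Y\supseteq X$. Let the partition $(C,D)$ show
that $W$ is not well-linked in $L'$. If $\lambda'(C\cap X)\ge j$, then submodularity
gives $\lambda(C\cup X)\le\lambda'(C)$, although $W$ is well-linked in $L$. The same
applies to $D$, and the claim follows.

For $j=0$ the claim shows that $X$ is empty. For $j>0$, the two claims together
cover $X-e$ by four sets $C\cap D$ with $C,D\subseteq X-e$,
$\lambda_{L\backslash e}(C)<j$ and $\lambda_{L/e}(D)<j$. By Lemma~\ref{conn}(a), each
of the four lies in a subset of $X$ with $\lambda<j$. Induction finishes the proof.
\end{proof}

\section{Matrices, blocks and grids}

From now on $G$ is fixed, and $\C$ is the class of matrices $A$ such that $L(G)$ is
not a minor of $L_A$. Until Section~\ref{secgrow}, \emph{bounded} means bounded in
terms of $\F$ and $G$ only.

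\subsection{Two ways to recognise a planar map}

\begin{lem}\label{grid}
Let $\alpha_{jj'}$, $0\le j,j'\le2n$, be scalars such that
$\sigma_{jj'}=\alpha_{jj'}-\alpha_{j'j}^\dagger$ is nonzero exactly when $|j-j'|=1$.
Let $A$ be the matrix on $\{(i,j)\mid 0\le i,j\le2n,\ i+j\hbox{ odd}\}$ with
$$A((i,j),(i',j'))=\alpha_{jj'}\quad\hbox{for } i\le i'.$$
If $A\in\C$, then $n$ is bounded.
\end{lem}

\begin{proof}
Scale the elements $(i,j)$ by factors depending on $j$ so that
$\sigma_{j\pm1,j}=\pm1$ for even $j$. Then $\sigma_{j\pm1,j}=\pm\eps$ for odd $j$. If
$i+j$ is even and $0<i,j<2n$, then
$$
A\,(e_{(i+1,j)}-e_{(i-1,j)})=\sigma_{j+1,j}\,e_{(i,j+1)}+\sigma_{j-1,j}\,e_{(i,j-1)},
$$
where the $e$'s are unit vectors. View the points with both coordinates even as the
vertices of a grid, and those with both coordinates odd as its faces. The elements
of $A$ are then its edges, which we direct rightwards and upwards.

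Swap all horizontal edges. The displayed vectors of $L_A$ become the pairs $(0,s)$
with $s$ the cut at an interior vertex, and $(t,0)$ with $t$ the boundary of a
face. They survive contraction of the outer cycle of the grid. They then span
$L(\Gamma)$, where $\Gamma$ is the grid with its outer cycle contracted. By
dimension, this minor equals $L(\Gamma)$. Every planar graph is a minor of a large
grid, so $n$ is bounded.
\end{proof}

\begin{lem}\label{array}
Let $A\in\C$ have a set $Y$ of elements and further elements $x_{ij}$,
$0\le i,j\le n$. Suppose that, modulo the span of the columns in $Y$, column
$x_{ij}$ equals $a_i+b_j$, where the $2n+2$ vectors $a_i,b_j$ are linearly
independent modulo that span. Then $n$ is bounded.
\end{lem}

\begin{proof}
Choose a basis $B$ of the columns that contains a maximal independent subset of
$Y$, all $x_{ii}$, and all $y_j:=x_{0j}$ with $j\ge1$. Then $A[B]$ is nonsingular and
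$A/B=0$. Modulo $Y$, column $x_{ij}$ is $x_{ii}-y_i+y_j$. Restrict $A*B$ to the $y_i$
and the $x_{ij}$ with $1\le i<j$. In this matrix, column $x_{ij}$ is
$e_{y_i}-e_{y_j}$.

By Ramsey's theorem we may assume that the submatrix $\Theta$ on the $y_i$ has
constant diagonal and is constant above it. Divide the indices into intervals $U$
of length $2\ell$. As $\ell$ divides $2\ell$ and $\binom{2\ell}{2}$, we have
$\one_U^{\top}\Theta\one_{U'}=0$ for all $U,U'$. In each interval contract the
elements $x_{i,i+1}$ and all $y_i$ but the first. The contracted submatrix has the
form $\left(\begin{smallmatrix}0&M^\dagger\\M&*\end{smallmatrix}\right)$ with $M$
square and nonsingular, and the contraction forces the coordinates $t_{y_i}$ in an
interval to be equal. So the remaining $y_i$ now carry the matrix
$(\one_U^{\top}\Theta\one_{U'})=0$, while the columns $x_{ij}$ joining them are
unchanged. On these elements we have the matrix of $L(K_m)$ with respect to a
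spanning star, where $m$ grows with $n$. Hence $n$ is bounded.
\end{proof}

\subsection{Blocks}

A \emph{frame} consists of a finite set $Z$ of \emph{hubs}, a subspace
$V\subseteq\F^Z$, and a form $\alpha$ on $V$, conjugate-linear in the first argument
and linear in the second. Put
$$\alpha^\dagger(v,w)=\alpha(w,v)^\dagger,\qquad \sigma=\alpha-\alpha^\dagger.$$
A \emph{block} is a finite set $P$ with vectors $v_p\in V$ and a matrix $\beta$ on
$P$. We usually record it by the array
$\Delta(p,q)=\beta(p,q)-\alpha(v_p,v_q)$, which satisfies
\begin{equation}\label{skew}
\Delta^\dagger(p,q)=\Delta(p,q)+\sigma(v_p,v_q).
\end{equation}
The \emph{rank} of $P$ is the dimension of the span of its vectors. Distinct
elements $p,q$ are \emph{adjacent} if $\Delta(p,q)\ne0$ or $\Delta(q,p)\neq0$; this
defines connected blocks and components.

The \emph{concatenation} $PQ$ is the block on the disjoint union of $P$ and $Q$ with
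$\beta(p,q)=\alpha(v_p,v_q)$ for $p\in P$, $q\in Q$. Thus $\Delta(p,q)=0$ and
$\Delta(q,p)=-\sigma(v_q,v_p)$. A matrix $A$ \emph{contains} $P$ if its ground set
contains $Z$ and $P$ disjointly, with $A[P]=\beta$ and $A[Z,p]=v_p$. Nothing is
required of $A[Z]$. If $p,q$ lie in different components of $P$, then
$\sigma(v_p,v_q)=0$, so in $P^k$ the entry between any copies of $p$ and $q$ is
$\alpha(v_p,v_q)$.

Blocks arise from Ramsey's theorem. Take a set of hubs and a long sequence of
disjoint sets of limited size in a matrix. There is a long subsequence whose
members can be labelled by one set $Q$ so that the entries among them, and between
them and the hubs, depend only on the labels and on the order of the members. Add
the first and last members to the hubs. The entry from $p$ in an earlier member to
$q$ in a later one is then a coordinate of $v_q$, and its adjoint is a coordinate of
$v_p$. These entries therefore define a form $\alpha$ on the span of the vectors, and
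the other members form $Q^k$. We call this \emph{homogenising} the sequence.

A block $P$ is \emph{persistent} if, for every $k$, some cohesive matrix in $\C$
contains $P^k$. The main technical results of the paper are the following.

\begin{thm}\label{small}
Connected persistent blocks have bounded rank.
\end{thm}

\begin{thm}\label{grow}
If\/ $\C$ contains arbitrarily large cohesive matrices, then there are connected
persistent blocks of arbitrarily large rank.
\end{thm}

They are proved in the next two sections. Together they give an $r$ such that
$L(G)$ is a minor of every cohesive subspace with at least $r$ elements. Given $L$
and a well-linked set $W$ of size at least $r$, remove elements outside $W$ for as
long as $W$ can be kept well-linked, and apply Lemma~\ref{cohesive}. This gives the
second part of Theorem~\ref{main}, and the first part follows from it.

\section{Proof of Theorem~\ref{small}}

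\subsection{Operations on blocks}

A family of blocks in one frame is \emph{admissible} if every concatenation of its
members is contained in a matrix from $\C$. A persistent block forms an admissible
family, and each admissible family lies in a maximal one. Fix any frame and any
maximal admissible family, and call its members \emph{available}. All bounds below
are independent of these choices. Concatenations, sub-blocks and scalings of
available blocks are available.

\begin{lem}\label{pivot}
Let $P$ be available, let $D=\Delta[Y]$ be nonsingular, and put $Q=P\setminus Y$ and
$N=\Delta[Q,Y]D^{-1}$.
\begin{itemize}
\item There is an available block $P/Y$ on $Q$ with
$$\Delta'=\Delta[Q]-N\Delta[Y,Q],\qquad v'_q=v_q-\sum_{y\in Y}\overline{N(q,y)}\,v_y.$$
\item If $\sigma=0$, form the matrix
$\hat P=\left(\begin{smallmatrix}0&v\\v^\dagger&\Delta\end{smallmatrix}\right)$ on
$Z\cup P$, where $v$ has columns $v_p$. The block read off in the same way from
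$\hat P*Y$, ignoring the corner on $Z$, is available.
\end{itemize}
\end{lem}

\begin{proof}
Consider a matrix $A$ on the hubs and a concatenation, and a vector $t$. For a block
$R$ of the concatenation put $v(t_R)=\sum_{x\in R}t_xv_x$. Let $u^-$ be the sum of
these vectors over the blocks before $R$, and $u^+$ the sum over $R$ and the later
blocks. Call $\xi=(t_Z,u^-,u^+)$ the \emph{state} before $R$. Then
$$
(At)_R=\Delta[R]\,t_R+h_\xi(R),\qquad
h_\xi(v)=v^\dagger t_Z+\alpha^\dagger(v,u^-)+\alpha(v,u^+),
$$
where $h_\xi(R)$ is the column of values $h_\xi(v_x)$. The state after $R$ is
$\xi\oplus v(t_R)$, where $\xi\oplus u=(t_Z,u^-+u,u^+-u)$. Note that
$h_{\xi\oplus u}=h_\xi-\sigma(\cdot,u)$.

On a copy of the sub-block $Y$, the condition $(At)_Y=0$ sends $\xi$ to
$\gamma(\xi)=\xi\oplus v(\tau)$, where $\tau=-D^{-1}h_\xi(Y)$. By (\ref{skew}),
$h_{\gamma(\xi)}(Y)=-D^\dagger\tau$, so the linear map $\gamma$ is invertible. Let
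$n$ be its order. Follow $P$ by $n-1$ copies of $Y$, and contract these copies
together with $Y\subseteq P$.

Given $t_Q$ and the state $\xi$ before $P$, the condition at $Y\subseteq P$ is
$Dt_Y=-\Delta[Y,Q]t_Q-h_\xi(Y)$. Then $(At)_Q=\Delta't_Q+(h_\xi(v'_q))_{q\in Q}$.
Define $\eta$ by $D^\dagger\eta+\Delta^\dagger[Y,Q]t_Q=0$, so that
$v'(t_Q)=v(t_Q)+v(\eta)$, and put $\xi'=\xi\oplus v'(t_Q)$. By (\ref{skew}),
$$h_{\xi'}(Y)=h_\xi(Y)+D\eta+\Delta[Y,Q]t_Q=D(\eta-t_Y).$$
Hence $\gamma(\xi')=\xi\oplus(v(t_Q)+v(t_Y))$, which is the state after $P$. The $n-1$
copies of $Y$ return this state to $\xi'$. Thus the contraction contains all vectors
$(t',A't')$, where $A'$ is formed from the concatenation with $P/Y$ in place of $P$
and the extra copies. By dimension it equals $L_{A'}$. Doing this for each occurrence
of $P/Y$ in a concatenation proves the first part.

Adjoin to $P$, for each $y\in Y$, an element $y'$ with vector $0$ whose only nonzero
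entries are $\beta(y,y')=1$ and its adjoint. In any matrix, adjoining $y'$ and
contracting $y$ is equivalent to swapping $y$. The same computation therefore
proves the second part.
\end{proof}

A \emph{letter} is an available block with one element, written $(v,\delta)$ with
$\delta$ its entry in $\Delta$. By (\ref{skew}), $\delta=0$ implies $\sigma(v,v)=0$. A
\emph{word} is a concatenation of letters. Contracting the first letter of a
two-letter word gives the following rule.
\begin{quote}
$(*)$ If $(u,\delta)$ and $(w,\delta')$ are letters with $\delta\ne0$ and
$\sigma(w,u)\ne0$, then $(w+cu,\delta')$ is a letter for some $c\ne0$.
\end{quote}

\subsection{Cubes, stars and cliques}

\begin{lem}\label{cube}
If $r_1,\dots,r_n$ are linearly independent and $(v_0+\sum_{i\in J}r_i,\delta)$ is a
letter for every $J\subseteq\{1,\dots,n\}$, then $n$ is bounded.
\end{lem}

\begin{proof}
We may replace the $r_i$ by sums of disjoint groups of them. A sum of $\ell$ vectors
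that agree at some hubs vanishes there. So we can successively choose new $r_i$ and
hubs $z_i$ with $r_i(z_i)\ne0$ and $r_i(z_j)=0$ for $j<i$. By Ramsey's theorem, make
the values $r_i(z_j)$, $v_0(z_i)$, $\alpha(r_i,r_j)$, $\alpha(v_0,r_i)$ and
$\alpha(r_i,v_0)$ depend only on the order relation between the indices. Now sum
groups of $2\ell$ consecutive vectors, keeping the first hub of each group. We obtain
$$r_i(z_j)=\mu\,[i=j]\quad(\mu\ne0),\qquad \alpha(r_i,r_j)=\alpha(v_0,r_i)=\alpha(r_i,v_0)=0.$$
Take a matrix in $\C$ containing a word that runs through all these letters many
times, and apply Ramsey's theorem to its hubs. We find ordered sets $X$ of letters
and $X'$ of hubs such that $A[X]$ and $A[X']$ each have constant diagonal and are
constant above it. Moreover $A[X',X]$ is a constant plus $\mu$ times the incidence
matrix of a bipartite graph, and this graph can be prescribed if $n$ is large enough.

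Consider a path component $y_1y_2\cdots y_{m-1}$ of the graph, starting in $X$ and
using consecutive elements on each side. Suppose that $t$ is supported on the path
and sums to zero on each side. Then $At$ vanishes off the path. For $y_i\in X'$,
$$(At)_{y_i}=(a^\dagger-a)u+(d-a)t_i+\mu(t_{i-1}+t_{i+1}),$$
where $a,d$ are the constants of $A[X']$ and $u$ is the sum of the earlier values of
$t$ on $X'$. A similar formula holds on $X$. Setting these expressions to zero gives
an invertible recurrence, with coefficients of period two, for the two running sums
and the pair $(t_{i-1},t_i)$. Started at $(0,0,0,1)$, it returns there after a bounded
even number $m$ of steps. For this $m$ we obtain such a vector $t$ with $t_1=1$ and
$At=0$.

Now prescribe the graph as follows. Put special hubs $z_i$, $z'_j$ and one isolated
hub at the end of $X'$. For every pair $i,j$ take a separate path as above, and join
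its first vertex $x_{ij}$ to $z_i$ and $z'_j$. Let $Y$ consist of the other vertices
of all the paths. Modulo the columns in $Y$, column $x_{ij}$ is
$\mu(e_{z_i}+e_{z'_j})$. Each column in $Y$ is constant on the special hubs, including
the isolated one. So the $e_{z_i},e_{z'_j}$ are independent modulo these columns, and
Lemma~\ref{array} bounds $n$.
\end{proof}

Let $M(a,d,b)$ denote a square array with $a$ above, $d$ on and $b$ below the
diagonal, and put $\nu=\ell(|\F|-1)$. Every invertible affine map of $\F$ has order
dividing $\nu$. Suppose that $d\notin\{a,b\}$ and that the size of $M=M(a,d,b)$ is a
multiple of $\nu$. If $\tau$ has partial sums $u_i=\sum_{j<i}\tau_j$ and total sum $u$,
then $M\tau=\gamma$ reads
\begin{equation}\label{rec}
u_{i+1}=\theta u_i+\frac{\gamma_i-au}{d-a},\qquad \theta=\frac{d-b}{d-a}\ne0 .
\end{equation}
For constant $\gamma$ this recurrence has period $\nu$, which forces $u=0$. Hence $M$
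is nonsingular. Also $M^{-1}\one$ repeats one fixed nonzero pattern of length $\nu$
and sum zero. The same holds for $\one^{\top}M^{-1}$.

\begin{lem}\label{star}
Let an available block consist of $p_0$ and $X=\{x_1,\dots,x_n\}$, where the $x_j$
have distinct vectors, $\Delta(p_0,x_j)\ne0$, and $\Delta[X]=M(a,d,b)$. Suppose that
either $d\notin\{a,b\}$, or $a=b=d$ and $\sigma$ vanishes on the vectors of $X$. Then
$n$ is bounded.
\end{lem}

\begin{proof}
Passing to a subsequence, we may assume that the vectors $v_j$ of the $x_j$ are
independent, and that $\Delta(p_0,x_j)$ and $\Delta(x_j,p_0)$ do not depend on $j$.

If $d\notin\{a,b\}$, divide $X$ into intervals of length $\nu$. Contract any union of
these intervals and keep only $p_0$. By Lemma~\ref{pivot} and (\ref{rec}), each interval
adds to the vector of $p_0$ a fixed nonzero combination of its own vectors, and
$\Delta(p_0,p_0)$ is unchanged. Lemma~\ref{cube} applies.

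In the other case, concatenate many copies of the block. The column of $x_j$ in copy
$i$ is $a_i+b_j$, where $b_j$ equals $v_j$ on the hubs and $\alpha(v_x,v_j)$ at every
other element $x$. The vector $a_i$ vanishes on the hubs and on the copies before the
$i$th, and is nonzero at $p_0$ in copy $i$. Lemma~\ref{array} applies with
$Y=\emptyset$.
\end{proof}

Let $d=d^\dagger$, $a\ne b$ and $a\ne b^\dagger$. A finite set of points in the plane,
no two sharing a coordinate, has a \emph{point matrix} with parameters $a,b,d$. Its
diagonal is $d$, and if $y$ lies to the right of $x$, its $(x,y)$ entry is $a$ or $b$
according as $y$ is above or below $x$.

\begin{lem}\label{points}
For all such $a,b,d$, some point matrix of bounded size is not in $\C$.
\end{lem}

\begin{proof}
There are finitely many triples, so it suffices to show that $\C$ cannot contain all
point matrices for one triple.

Suppose that $d=a$, so $a=a^\dagger$. Place the pairs $(i,j)$ of Lemma~\ref{grid} in the
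plane as follows. From left to right, list the groups $j\in\{0,1\}$, $j\in\{2,3\}$, and
so on. From bottom to top, list the groups $j=0$, $j\in\{1,2\}$, $j\in\{3,4\}$, and so on.
Order each group by $i$. The two orders disagree exactly on the pairs $(i,j)$,
$(i',j+1)$ with $i'<i$. We obtain the matrix of Lemma~\ref{grid} with
$\alpha_{j+1,j}\in\{b,b^\dagger\}$ and all other $\alpha_{jj'}=a$. The case $d=b$ follows
by turning the plane upside down.

Suppose that $d\notin\{a,b\}$. Take $n$ horizontal bands, and as hubs take $n+1$ points
on the far left that enclose and separate the bands. Let $w_j$ stand for a new point
in band $j$, to the right of all earlier points and above those in its band. Since
$a\ne b$, the $w_j$ have independent vectors on the hubs. They form an admissible
family of letters, with $\alpha(w_j,w_{j'})=a$ for $j\le j'$ and $b$ otherwise. The word
$w_n\cdots w_1$ has $\Delta=M(0,\,d-a,\,b^\dagger-a)$. Here $b^\dagger-a\ne0$ and
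$d-a\notin\{0,b^\dagger-a\}$. For large $n$ this contradicts Lemma~\ref{star}, with the
last letter as $p_0$.
\end{proof}

The \emph{letter graph} has as vertices the vectors of letters; distinct $u,w$ are
adjacent if $\sigma(u,w)\ne0$.

\begin{lem}\label{letters}
The components of the letter graph have bounded size.
\end{lem}

\begin{proof}
\emph{Cliques are bounded.} In a large clique, Ramsey's theorem gives letters
$u_1,\dots,u_n$ with a common diagonal entry $d$ in $\beta$ and with
$(\alpha(u_j,u_{j'}))=M(a,a_0,b)$, where $a\ne b^\dagger$. If $a\ne b$, the words in
distinct letters give all point matrices of size at most $n$, and Lemma~\ref{points}
applies.

So let $a=b$. Then $a\ne a^\dagger$, and $d\notin\{a,a^\dagger\}$ since $d=d^\dagger$. If
$a_0=a$, the word $u_1\cdots u_n$ has $\Delta=M(0,d-a,a^\dagger-a)$, and
Lemma~\ref{star} applies.

If $a_0\ne a$, we may assume that $\nu\mid n$. Put $u_1\cdots u_n$ in front of an
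arbitrary word and contract it in the resulting matrix. Its submatrix is
$M=M(a,d,a^\dagger)$, and the column of a later letter $u_j$ on it is
$\gamma_j=a\one+(a_0-a)e_j$. The contraction replaces $\alpha(u_j,u_{j'})$ by
$$\alpha'(u_j,u_{j'})=\alpha(u_j,u_{j'})-\gamma_j^\dagger M^{-1}\gamma_{j'},$$
alters the diagonal correspondingly, and leaves $\sigma$ unchanged. Let $j<k<j'$ be
multiples of $\nu$. In (\ref{rec}) we have $\theta\ne1$, so $\tau=M^{-1}(e_j-e_{j'})$ has
sum zero and $\tau_k\ne0$. Therefore $\alpha'(u_k,u_j)\ne\alpha'(u_k,u_{j'})$. Applying
Ramsey's theorem to the multiples of $\nu$ brings us back to the case $a\ne b$.

\emph{Degrees are bounded.} Otherwise some vertex has many pairwise nonadjacent
neighbours, which are vectors of letters with a common $\delta$. Form a word from these
letters, followed by a letter $p_0$ for the vertex itself. Then $\Delta[X]=M(0,\delta,0)$,
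and Lemma~\ref{star} applies whether or not $\delta=0$.

\emph{Induced paths are bounded.} Let the letters $(u_j,\delta_j)$ form an induced
path. Suppose that $\delta_{i+1},\dots,\delta_k\ne0$. Repeated use of $(*)$ gives a letter
$$(u_i+c_{i+1}u_{i+1}+\dots+c_ku_k,\ \delta_i)$$
with all $c_j\ne0$. As $k$ varies, these vectors are distinct neighbours of $u_{i-1}$. So
runs of nonzero $\delta_j$ have bounded length. Apply the displayed formula to each
letter with $\delta_i=0$ and the whole run that follows it. From a long path we obtain
a long induced path of letters, all with $\delta=0$. A word in them gives the matrix of
Lemma~\ref{grid}, so the path has bounded length.

A connected graph with bounded degrees and bounded induced paths has bounded size.
\end{proof}

\subsection{Connected blocks}

Let $P$ be an available connected block. Shrinking the frame, we may assume that
its vectors span $V$. We must bound $\dim V$.

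\paragraph{\sc The case $\sigma\ne0$.}
Choose $p,q\in P$, possibly equal, with $\sigma(v_p,v_q)\ne0$. Let $K$ be the component of
$v_p$ in the letter graph, and $U$ its span. The vector $w$ of a letter lies in $K$ if
and only if $\sigma(w,U)\ne0$. By Lemma~\ref{letters} it suffices to prove that $U=V$.

If $U\ne V$, some available block contains a path $p_0\cdots p_r$ with vectors
$v_0\in K$ and $v_r\notin U$. Choose $r$ least over all available blocks and restrict to
the path. The path is induced, and $v_1,\dots,v_{r-1}\in U\setminus K$. Hence
$\sigma(v_i,v_j)=0$ for $i\ne j$. By (\ref{skew}), both entries of $\Delta$ on each edge are
nonzero.

If $\Delta(p_0,p_0)\ne0$, contract $p_0$. This replaces $v_1$ by $v_1+cv_0\in K$, with
$c\neq0$. If $\Delta(p_0,p_0)=0$ and $r\ge2$, contract $\{p_0,p_1\}$. This replaces $v_2$ by
$v_2+cv_0\in K$. In both cases we get a shorter path, or $v_r\in U$.

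Finally let $\Delta(p_0,p_0)=0$ and $r=1$. Then $\sigma(v_0,v_0)=0$. Append a letter with
vector $w\in K$ such that $\sigma(w,v_0)\ne0$, and contract $\{p_0,p_1\}$. We obtain a letter
with vector $w+c'v_0+cv_1$, where $c\ne0$. This vector is not $\sigma$-orthogonal to $v_0$,
so it lies in $K$. Thus $v_1\in U$, a contradiction.

\paragraph{\sc The case $\sigma=0$, step 1.}
Now $\Delta^\dagger=\Delta$ for all blocks. We show by induction on $r$ that, in any
available block, a ball of radius $r$ carries a bounded number of distinct vectors, the
bound depending on $r$.

For $r=1$, apply Ramsey's theorem to neighbours with distinct vectors to get
$\Delta[X]=M(a,d,a^\dagger)$. As $d=d^\dagger$, one of the alternatives of
Lemma~\ref{star} holds.

Let $r\ge2$, and suppose that the ball about $p_0$ carries many vectors. Choose many
elements $x_j$ at distance $r$ whose vectors are independent modulo the span of the
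ball of radius $r-1$. Choose shortest paths $p_0\cdots z_jy_jx_j$. By the case $r=1$, every
element is adjacent to a bounded number of the $x_j$. So, after passing to a large
subfamily and restricting to the union of its paths, $y_j$ is the only neighbour of
$x_j$ and the $y_j$ are distinct. We may also assume that the entries $\Delta(x_j,x_j)$
are all nonzero or all zero.

If they are nonzero, contract the $x_j$. This adds a nonzero multiple of $v_{x_j}$ to
$v_{y_j}$ and preserves adjacency, contradicting the bound for radius $r-1$.

If they are zero, contract any collection of the pairs $\{x_j,y_j\}$, having deleted the
other pairs. On the remaining elements $\Delta$ is unchanged. The vector of such an
element $z$ gains a fixed nonzero multiple of $v_{x_j}$ for each contracted $y_j$ adjacent
to $z$. By Lemma~\ref{cube}, each $z$ is therefore adjacent to a bounded number of the
$y_j$. This is already a contradiction if $r=2$. If $r>2$, contract all the pairs. Then the
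$z_j$ carry many distinct vectors, again contradicting the induction hypothesis.

\paragraph{\sc The case $\sigma=0$, step 2.}
Replace $P$ by an available connected block of at least the same rank with as few
elements as possible. The rank of $P$ is $\lambda(Z)$ in $\hat P$. If $P-p$ is connected,
then by minimality $v_p$ is not spanned by the other vectors.

Otherwise $p$ is a cut vertex. By Lemmas~\ref{conn}(c) and \ref{pivot}, contracting $p$ in
$\hat P$ gives an available connected block, which must have smaller rank. So
$L_{\hat P}$ has a vector supported on $Z\cup p$ with $s_p=0$ and $t_p\ne0$. This says that
column $p$ of $\Delta$ is $(h(v_q))_{q\in P}$ for a conjugate-linear functional $h$. Distinct
cut vertices have distinct columns.

For $X\subseteq P$, let $X^+$ consist of $X$ and its neighbours, and let $\rho$ be the rank
of $X^+$. Counting the two kinds of elements gives
\begin{equation}\label{ball}
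|X|\le\rho+|\F|^{\rho}.
\end{equation}
By (\ref{ball}) and step 1 with $r=2$, the degrees in $P$ are bounded.

Let $Y=\{1,\dots,n\}$ be an induced path. Two consecutive leading principal minors of
its tridiagonal matrix cannot both vanish. Shortening the path by at most one, we may
assume that $D=\Delta[Y]$ is nonsingular. Up to nonzero factors, the entries $(1,i)$ and
$(i,n)$ of $D^{-1}$ are $\det D[\{i+1,\dots,n\}]$ and $\det D[\{1,\dots,i-1\}]$. Expanding
$\det D$ along row $i$ shows that these do not both vanish, and the entry $(1,n)$ is
nonzero. Restrict to $Y^+$ and pivot on $Y$. The rank is unchanged, and every element is
now within distance $3$ of the element $1$. By step 1 and (\ref{ball}), $n$ is bounded.

Hence $|P|$ is bounded, and so is its rank. This proves Theorem~\ref{small}.

\section{Proof of Theorem~\ref{grow}}\label{secgrow}

We need a way of shortening a path without disturbing the rest of a matrix.

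\begin{lem}\label{splice}
Let the ground set of $A$ be divided into consecutive parts
$X^-,x_1,\dots,x_s,X^+$, and let $x_0\in X^-$ and $x_{s+1}\in X^+$. Let each element $x$
have a column vector $v_x$ and a row vector $f_x$ of length $d$. Whenever $y$ precedes $x$
and one of them is among $x_1,\dots,x_s$, suppose that $A(y,x)\ne f_yv_x$ if and only if
$(y,x)=(x_i,x_{i+1})$ for some $i$.

If $s\ge|GL_{2d+2}(\F)|$, then there is a set $Y=\{x_{a+1},\dots,x_b\}$, with
$0\le a<b\le s$, such that $A[Y]$ is nonsingular and $A/Y$ differs from $A$ in exactly the
entries $(x_a,x_{b+1})$ and $(x_{b+1},x_a)$.
\end{lem}

\begin{proof}
Abbreviate $x_i$ to $i$ in subscripts, and put $c_i=A(x_i,x_{i+1})-f_iv_{i+1}\ne0$. For a
vector $t$, let $l_i$ be the sum of $t_y\bar f_y^{\top}$ over the elements before $x_i$, and
$r_i$ the sum of $t_yv_y$ over the others. Then
$$(At)_i=v_i^\dagger l_i+f_i(r_i-t_iv_i)+A(x_i,x_i)t_i+c_{i-1}^\dagger t_{i-1}+c_it_{i+1}.$$
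So $(At)_i=0$ amounts to $\xi_{i+1}=\gamma_i\xi_i$, where
$\xi_i=(l_i,r_i,c_{i-1}^\dagger t_{i-1},t_i)$ and $\gamma_i\in GL_{2d+2}(\F)$ does not depend
on $t$. By the pigeonhole principle, $\gamma_b\cdots\gamma_{a+1}=1$ for some $a<b$.

If $t$ is supported on $Y$ and $(At)_Y=0$, then $\xi_{a+1}=(0,*,0,*)$ equals
$\xi_{b+1}=(*,0,*,0)$. Both vanish, so $t=0$ and $A[Y]$ is nonsingular.

Now prescribe $t$ outside $Y$. Start the recurrence at $(l,r,c_a^\dagger t_a,t_{b+1})$, where
$l$ and $r$ are the appropriate sums over the elements before and after $Y$ respectively.
It returns to this value. So it extends $t$ to $Y$ with $(At)_Y=0$ and
$$\sum_{y\in Y}t_y\bar f_y^{\top}=0,\quad\sum_{y\in Y}t_yv_y=0,\quad
t_{a+1}=t_{b+1},\quad c_b^\dagger t_b=c_a^\dagger t_a.$$
Outside $Y$, the only contributions of $t_Y$ to $At$ are $c_at_{b+1}$ at $x_a$ and
$c_a^\dagger t_a$ at $x_{b+1}$.
\end{proof}

\paragraph{\sc An extremal block.}
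Homogenising single elements in large cohesive matrices shows that some one-element
block is persistent. Suppose that the theorem fails, and let $P$ be a connected
persistent block of the greatest rank $m$. Discarding hubs, we may assume that
$V=\F^Z$ is spanned by the $v_p$. In this section \emph{bounded} also allows dependence
on $P$. We shall find, for every $k$, a cohesive matrix in $\C$ containing $C^k$, where $C$
is a connected block of rank greater than $m$, with a bounded number of elements and of
hubs. One such $C$ occurs for infinitely many $k$, which is a contradiction.

There is a $k_0$ with the following property. If a cohesive matrix in $\C$ contains
$P^{k_0}$, and a further element has the same row on each copy of $P$, then this row is
$(f(v_p))_{p\in P}$ for a linear functional $f$ on $V$. Otherwise we could make that element
a new hub and obtain a persistent block of rank $m+1$.

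\paragraph{\sc The exploration.}
Start with a cohesive matrix $A\in\C$ containing a very long power of $P$. Write
$v_x=A[Z,x]$ for every element $x$. We maintain a \emph{past}
$\Pi=Z\cup N_0\cup\dots\cup N_j$ and, disjoint from it, a \emph{future} consisting of many of
the copies of $P$. The sets $N_i$ are called \emph{nodes}. Every $y\in\Pi$ has a functional
$f_y$ with $A(y,x)=f_y(v_x)$ for all $x$ in the future. We may replace $A$ by an equivalent
matrix, but only if this changes no entry on the union of the past and the current
future. Initially $N_0$ consists of the first $g(m)+1$ copies, and the future of all the
others.

To construct the next node, call the first and last $2|P|$ future copies the left and right
\emph{buffers}. Let $B$ be their union, and $T$ the union of the other future copies. For
$y\notin T$, let $f_y$ be a functional that describes row $y$ on as many copies in $T$ as
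possible, with ties broken by a fixed order. By the choice of $k_0$, it does so on at
least a fraction $|\F|^{-|P|}$ of them. For $y\in\Pi\cup B$ it does so on all of them. Draw
an \emph{arc} $y\to x$ if $A(y,x)\ne f_y(v_x)$. No arc leaves a hub, and there is no arc from
the past to the future.

A set disjoint from $T$ that no arc leaves has $\lambda\le m$. Since $A$ is cohesive and
$|\Pi|,|T|>g(m)$, there is a directed path $x_0x_1\cdots x_{s+1}$ from $\Pi$ to $T$. Choose $s$
least over all such paths and all permitted replacements of $A$. There are then no arcs
from $\Pi$ to $x_i$ for $i\ge2$, from $x_i$ to $x_{i'}$ for $i'>i+1$, or from $x_i$ to $T$ for
$i<s$.

We claim that $s$ is bounded. Otherwise $x_1\cdots x_s$ has a long segment avoiding $B$. Apply
Lemma~\ref{splice} to the interior of this segment, in the submatrix on $\Pi\cup B\cup T$
and the path. Put $\Pi$, $B$ and the earlier part of the path in $X^-$, and the rest in
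$X^+$. To meet the hypothesis at $B$, extend each $v_x$ by the coordinates $A[B,x]$, give each
element of $B$ its coordinate functional, and extend the other $f_y$ by zero. The pivot
supplied by the lemma is a permitted replacement. It creates an arc that shortens the path,
a contradiction.

Let $P'$ be the copy containing $x_{s+1}$. Among the copies in $T$ on which $f_{x_s}$ describes
row $x_s$, at least half lie on one side of $P'$. These become the new future. Reversal of the
order interchanges $\alpha$ and $\alpha^\dagger$, so by symmetry we may assume that they lie to
the right. Give each $y\in P'$ the functional $f_y=\alpha(v_y,\cdot)$, as in the left buffer. Let
$N_{j+1}$ consist of $x_1,\dots,x_s$ and of all elements reachable from $x_{s+1}$ by arcs within
$P'$ and the left buffer.

This node contains a whole copy of $P$. Indeed, let $p,q\in P$ be adjacent. If
$\sigma(v_p,v_q)=0$, there are arcs in both directions between $p$ and $q$ in each of these
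copies. Otherwise there are arcs from either of them to the other in every earlier copy. If
no edge of the second kind exists, all of $P'$ is reachable. If one does, any two elements of
$P$ are joined by a walk of length less than $2|P|$ that uses it. Then the whole first copy of
the buffer is reachable.

The length of the future decreases by a bounded factor, so we can make any prescribed number
of steps. Let $A$ now be the final matrix. Arcs between elements of the past are defined by
their functionals, which have not changed since they entered it. For $j\ge1$ we have the
following.
\begin{itemize}
\item The node $N_j$ has bounded size. It contains a copy $B_j$ of $P$ that belonged to the
future at all earlier stages.
\item There is an arc from an earlier node to $N_j$. All such arcs have the same head, and all
of $N_j$ is reachable from this head within $N_j$.
\end{itemize}

\paragraph{\sc A connectivity estimate.}
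Let $S$ be the union of $Z$ and some nodes, and let $\lambda_S$ be the connectivity function of
$A[S]$. We record two facts about a set $Y\subseteq S\setminus Z$.
\begin{itemize}
\item[(i)] \emph{If $B_j\subseteq Y$, and there is an arc $y\to x$ with $x\in Y$ and
$y\in S\setminus Y$ in a node earlier than $N_j$, then $\lambda_S(Y)>m$.}

On $B_j$, the rows in $Z$ are independent and row $y$ is their combination given by $f_y$. This
relation fails at $x$.

\item[(ii)] \emph{If $\lambda_S(Y)\le m$ and $Y$ meets at least $s_1=2^{|P|}(m+2)+2$ of the copies
$B_j$, then $Y$ contains two of them.}

Otherwise $Y$ meets $m+3$ copies in the same nonempty proper subset of $P$. Take adjacent $p,q$
with $p$ outside this subset and $q$ inside. Their copies give a submatrix $M(a,d,b)$ of size
$m+3$ with $a,d,b$ not all equal. Subtracting $b$ from all entries shows that its rank is at
least $m+1$.
\end{itemize}

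Define the \emph{parent} of $N_j$ to be the earliest node sending an arc to it. This makes the
nodes into a tree with root $N_0$. After sufficiently many steps, either some node has many
children or there is a long path from the root.

\paragraph{\sc Many children.}
Many of the children receive an arc from the same element $y$ of their parent. Homogenise them
with hubs $Z\cup y$, keeping the copies $B_j$ in fixed positions. We obtain $Q^k$, and may assume
that $k\ge s_1$. Let $C$ be a component of $Q$ meeting these positions, and let $Y$ be the union
of its $k$ copies. Let $S$ consist of $Z$, the parent and the homogenised children.

Only the rows in $Z\cup y$ and in the children will be used, so we may discard the other
elements of the parent from $S$; facts (i) and (ii) remain valid. Every row of $S\setminus Y$,
restricted to $Y$, is then a linear function of the vectors of $C$. Thus $\lambda_S(Y)$ is at
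most the rank of $C$.

If that rank is at most $m$, then by (ii) $Y$ contains copies $B_j$ and $B_{j'}$ with $j<j'$. A
directed path from $y$ through $N_j$ to $B_j$ has an arc entering $Y$. Now (i), applied with
$B_{j'}$, gives a contradiction. So $C$ has rank greater than $m$, as required.

\paragraph{\sc A long path.}
Let $M_0=N_0,M_1,\dots,M_n$ be its nodes, and let $S$ be their union with $Z$. By the definition
of a parent, there are no arcs from $M_a$ to $M_b$ for $b\ge a+2$. The arcs from $M_a$ to
$M_{a+1}$ have one head. Hence
\begin{equation}\label{cuts}
\lambda_S(Z\cup M_0\cup\dots\cup M_a)\le m+1\qquad\hbox{for all }a.
\end{equation}
Every element of $M_a$ is reachable from $M_0$ within $M_0\cup\dots\cup M_a$. Put $H^-=Z\cup M_0$
and $H^+=M_{n-1}\cup M_n$. By (i), every set separating $H^-$ from $H^+$ has $\lambda_S>m$. By
Lemma~\ref{conn}(b), pivots inside $S$ turn $A$ into a matrix $A'$ with
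$\rk A'[H^-,H^+]=m+1$. The matrix $A'$ is cohesive, belongs to $\C$, and has the same function
$\lambda_S$.

Group $M_1,\dots,M_{n-2}$ into \emph{stretches} of $s_1|\F|^{(2m+2)^2}$ consecutive nodes. Consider
the rows of $A'[S]$ restricted to one stretch. By (\ref{cuts}), the rows before the stretch span
a space of dimension at most $m+1$, and are spanned by the rows in $H^-$. Likewise the rows after
it span a space of dimension at most $m+1$, and are spanned by the rows in $H^+$. Homogenise the
stretches in $A'$ with hubs $H^-\cup H^+$. We obtain $Q^k$, where $Q$ has bounded size and rank at
most $2m+2$.

Fix one of these $k$ stretches, and group its components according to the span of their vectors.
There are at most $|\F|^{(2m+2)^2}$ possible spans. So for some span $V_0$, the union $Y$ of the
corresponding components meets at least $s_1$ of the copies $B_j$. On $Y$, every row of
$S\setminus Y$ is a linear function of the vectors in $V_0$. For the rows in the stretch this holds
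because $Y$ is a union of components, and for the other rows it was shown above. Thus
$\lambda_S(Y)\le\dim V_0$.

If $\dim V_0\le m$, then by (ii) $Y$ contains two of the copies $B_j$. A directed path from $M_0$
to the earlier of them has an arc entering $Y$, and (i), applied with the later one, gives a
contradiction. So some component $C$ of $Q$ has rank greater than $m$. This completes the proof of
Theorem~\ref{grow}, and hence of Theorem~\ref{main}.

\section{Consequences, and infinite fields}

For $L(G)$, the function $\lambda$ is the connectivity function $r(X)+r(E\setminus X)-r(E)$ of the
cycle matroid, so grids have unbounded branch-width. Oum \cite{oum12} proved that every infinite
sequence of symmetric or skew-symmetric matrices of bounded branch-width over a finite field has a
term isomorphic to a principal submatrix of a Schur complement of a later term. These two facts
and Theorem~\ref{main} give the following.

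\begin{thm}
Let\/ $\F$ be a finite field.
\begin{itemize}
\item A minor-closed class of Lagrangian subspaces over\/ $\F$ has bounded branch-width if and only
if it omits the subspace of some planar map.
\item For every planar graph $G$, the orthogonal and the symplectic Lagrangian subspaces over\/
$\F$ with no minor $L(G)$ are well-quasi-ordered by minors.
\end{itemize}
\end{thm}

To recover the theorem of \cite{ggw}, apply Theorem~\ref{main} to $U\oplus U^\perp$, where
$U\subseteq\F^E$ represents a matroid, and take a grid for $G$. The matroid of the grid is connected,
so the equivalence swaps all of its elements or none. We obtain the grid or its planar dual as a
matroid minor, and each of these contains a large grid.

For $\F=\F_2$, the minors of a matrix with zero diagonal are the pivot-minors of the corresponding
graph. The fundamental graphs of planar graphs are exactly the bipartite circle graphs \cite{df}.
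So every graph of large rank-width has any given bipartite circle graph as a pivot-minor, as
conjectured in \cite{oum09}. Allowing a nonzero diagonal covers the symplectic representations of
maps on non-orientable surfaces given in \cite{bbg}.

The field must be finite. Over an infinite field, generic alternating matrices have unbounded
branch-width. In every minor of such a matrix, all admissible transversals of one parity are bases.
So not even the map of a $4$-cycle on the sphere is a minor.

\end{document}
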